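\documentclass[10pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\wid}{\mathsf{w}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Hard phase and dense clusters for Ising perceptron models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Ising perceptron models with subgaussian disorder whose constraint set is a finite union of intervals. We prove that each of them has a hard phase: on an interval of densities strictly below the capacity, the solutions have the overlap gap property, and stable algorithms (including polynomials of degree $o(N)$) succeed with vanishing probability. This covers the half-space model at every margin, in particular the classical model at margin zero. We also prove that, at every density, a stable algorithm locates an isolated solution with vanishing probability. This answers a question of Gong--Huang--Li--Sellke (2026), who obtained the bound $0.84233$. Lipschitz algorithms and polynomials of bounded degree can only reach solutions with exponentially many other solutions nearby. The proofs build on the ``add one constraint'' method of Nakajima--Sun (2022).
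\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \textbf{Ising perceptron} asks for a point of $\{-1,+1\}^N$ lying in each of $M=N\alpha$ independent random half-spaces. For half-spaces through the origin, Krauth and M\'ezard \cite{KM} predicted that such points exist up to the \textbf{capacity} $\alpha_\star\approx0.833$, and this is now a theorem \cite{DS,Huang,Shmalo}. Finding a solution seems to be another matter. Baldassi et al.\ \cite{BILSZ} proposed the following picture. Almost all solutions are \textbf{isolated}. Efficient algorithms reach only the rare solutions that lie in \textbf{dense clusters}. These clusters break apart at a density near $0.77$, which leaves a \textbf{hard phase} where solutions exist but cannot be found.

The first part of this picture was recently proved by Gong and Li \cite{GL}. Less is known about the other two. The standard rigorous evidence for a hard phase is the \textbf{overlap gap property}, which rules out algorithms that depend stably on their input. For the half-space model it has been established below the capacity when the margin is very negative \cite{LSZ}. To our knowledge the classical case, raised in \cite{GKPX}, has remained open. As for isolated solutions, Gong, Huang, Li, and Sellke \cite{GHLS} showed that a stable algorithm locates one with probability at most $0.84233$, and asked whether the probability in fact tends to zero.

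We settle both questions, for a family of models that contains the half-space and symmetric perceptrons at all margins. For each model in the family we prove:
\begin{itemize}
\item There is a \textbf{hard phase}. On an interval of densities ending at the capacity, the overlap gap property holds and stable algorithms succeed with probability $o_N(1)$.
\item At every density, stable algorithms locate \textbf{isolated solutions} with probability $o_N(1)$.
\item The solutions that they do reach lie in \textbf{dense clusters}, whose size is exponential in $N$ for Lipschitz algorithms and for polynomials of bounded degree.
\end{itemize}
Our starting point is the method of Nakajima and Sun \cite{NS}: condition on all constraints but one, treat the surviving configurations as an arbitrary subset of the cube, and estimate what the last constraint can do to that subset. They used this to prove sharp thresholds and universality. It suits algorithmic questions as well, because it needs no formula for the capacity or the free energy.

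The rest of the introduction has three parts:
\begin{itemize}
\item In \S\ref{ss:hard} we define the models and state the results on the hard phase (Theorems~\ref{t:ogp} and \ref{t:hard}).
\item In \S\ref{ss:dense} we state the results that hold at every density (Theorems~\ref{t:dense} and \ref{t:isolated}).
\item In \S\ref{ss:lit} we compare with earlier work and indicate which ideas we borrow.
\end{itemize}

\subsection{Overlap gap and hard phase}\label{ss:hard}

Write $\Sigma_N\equiv\{-1,+1\}^N$, let $\dist$ be the Hamming distance, and let $\|\cdot\|$ be the euclidean norm. A \textbf{model} is a set $U$ together with a disorder distribution, both independent of $N$, subject to the following standing assumption.

\begin{ass}\label{a:model}
The set $U\subseteq\R$ is a finite union of (possibly unbounded) intervals, and both $U$ and its complement have nonempty interior. The vectors $\xi,\xi^1,\xi^2,\ldots\in\R^N$ are independent. Their entries are i.i.d.\ with mean zero and variance one, and $\E\exp(\lambda\xi_i)\le\exp(\nu\lambda^2/2)$ for some $\nu<\infty$ and all $\lambda\in\R$.
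\end{ass}

The \textbf{half-space perceptron} with margin $\kappa$ is the case $U=[\kappa,\infty)$, and the \textbf{symmetric perceptron} is the case $U=[-\kappa,\kappa]$. Let $G$ be the matrix with rows $\xi^1,\ldots,\xi^M$, and define
\[
h_\sigma(\xi)\equiv\frac{(\xi,\sigma)}{N^{1/2}}\,,\qquad
H(\sigma)\equiv H_G(\sigma)\equiv\sum_{a\le M}\Ind{h_\sigma(\xi^a)\notin U}\,.
\]
We abbreviate $h_\sigma\equiv h_\sigma(\xi)$. A \textbf{solution} is a point $\sigma\in\Sigma_N$ with $H(\sigma)=0$, and $Z_M$ denotes the number of solutions. By \cite[Cor.~1.10]{NS} there is a sequence $\alpha_N$, with $0<\alpha_-\le\alpha_N\le\alpha_+<\infty$, such that for each fixed $\delta>0$,
\begin{equation}\label{e:threshold}
\P(Z_M>0)=\begin{cases}1-o_N(1)&\text{if }M\le N(\alpha_N-\delta),\\ o_N(1)&\text{if }M\ge N(\alpha_N+\delta).\end{cases}
\end{equation}
We call $\alpha_N$ the capacity. Our first theorem says that, starting strictly below the capacity, \emph{every} approximate solution is surrounded by an energy barrier of linear height.

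\begin{thm}[overlap gap below the capacity]\label{t:ogp}
There are constants $c_\star,\epsilon_\star>0$, depending only on the model, with the following property. For each $\epsilon\in(0,\epsilon_\star)$ there exist $\delta,\gamma,c>0$ such that, for $N$ large and $M\ge N(\alpha_N-\delta)$, with probability at least $1-e^{-cN}$ we have
\[
H(\tau)\ge c_\star\big(N\dist(\sigma,\tau)\big)^{1/2}
\]
for all $\sigma,\tau\in\Sigma_N$ satisfying $H(\sigma)\le N\gamma$ and $N\epsilon\le\dist(\sigma,\tau)\le N\epsilon_\star$.
\end{thm}

In particular, no two solutions are at a distance in $[N\epsilon,N\epsilon_\star]$. This obstructs all algorithms that are insensitive to a single constraint, in the following sense.

\begin{dfn}\label{d:stable}
An \textbf{algorithm} is a measurable map $\A(G)\equiv\A(G,\omega)\in[-1,1]^N$, where $\omega$ is an independent random seed. Let $G'$ be obtained from $G$ by resampling one uniformly random row. The \textbf{sensitivity} of $\A$ is
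\[
\Delta\equiv\frac1N\,\E\|\A(G,\omega)-\A(G',\omega)\|^2\,.
\]
A sequence of algorithms is \textbf{stable} if $\Delta=o_N(1)$.
\end{dfn}

This class contains the ones usually considered, as we verify in \S\ref{ss:resample}:
\begin{enumerate}[(a)]
\item Let $P$ be an $\R^N$-valued polynomial of degree $D$ in the entries of $G$, with $\E\|P\|^2\le CN$. Clipping its coordinates to $[-1,1]$ gives an algorithm with $\Delta\le2CD/M$.
\item For gaussian disorder, an $L$-Lipschitz algorithm has $\Delta\le2L^2/M$.
\item For gaussian disorder, let $\tilde G\equiv(1-\eta)^{1/2}G+\eta^{1/2}G''$, where $G''$ is an independent copy of $G$ and $\eta\ge2/M$. If $\|\A(G)-\A(\tilde G)\|/N^{1/2}\to0$ in probability, then $\A$ is stable. This includes the stable algorithms of \cite{GHLS}, where $\eta\gg(\log N)/N$.
\end{enumerate}

\begin{thm}[hard phase]\label{t:hard}
There are constants $\delta,\gamma,r,c>0$, depending only on the model, such that the following holds for $N$ large and $M\ge N(\alpha_N-\delta)$. For any algorithm $\A$, the probability
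\[
p\equiv\P\Big(\|\A(G)-\sigma\|\le rN^{1/2}\textup{ for some $\sigma\in\Sigma_N$ with }H(\sigma)\le N\gamma\Big)
\]
satisfies $p^2\le k\Delta/r^2+e^{-ck}$ for all $0<k\le cN$. In particular $p=o_N(1)$ if $\A$ is stable.
\end{thm}

Thus for $M=\lfloor N(\alpha_N-\delta/2)\rfloor$ solutions exist with high probability, but polynomials of degree $o(N)$ do not even come close to an approximate solution. The constant $\delta$ that we obtain is not explicit, and we make no claim about the predicted value $0.77$.

The proof compares two exponents. If $\dist(\sigma,\tau)=Nx$, then a new constraint accepts $\sigma$ and rejects $\tau$ with probability of order $x^{1/2}$. For small $x$ this outweighs the entropy $x\log(1/x)$ of the choices of $\tau$. We show that the exponential rate for such \emph{pairs} is therefore below the rate for single configurations, by an amount that stays bounded away from zero as the capacity is approached. On the other hand, the ``add one constraint'' estimate forces the rate for single configurations to tend to zero at the capacity. So the rate for pairs turns negative first. We run the comparison with soft constraints, which gives both the barrier and an exponentially small error probability.

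\subsection{Dense clusters and isolated solutions}\label{ss:dense}

For $x\in\R^N$, let $Z(x,r)$ denote the number of solutions $\sigma$ with $\|\sigma-x\|\le rN^{1/2}$. The next theorem says that an algorithm of low sensitivity cannot be close to one solution without being close to many.

\begin{thm}[dense clusters]\label{t:dense}
For each $\alpha>0$ there exist $r_0,c>0$ such that, for $N$ large and $M\ge N\alpha$, every algorithm satisfies
\[
\P\Big(Z(\A(G),r)\ge1\textup{ and }Z(\A(G),3r)\le e^k\Big)\le\frac{k\Delta}{r^2}+4e^{-ck}
\]
for all $0<r\le r_0$ and all integers $1\le k\le M$.
\end{thm}

For fixed $r$ and polynomials of degree $D$, the bound is $o_N(1)$ whenever $1\ll k\ll N/D$. In particular, polynomials of bounded degree and Lipschitz algorithms reach solutions of vanishing local entropy with probability $o_N(1)$. We do not know if this last statement extends to all stable algorithms. The radius $r$ may depend on $N$, so the theorem also applies to solutions isolated at a sublinear distance. At the price of a weaker count, we can remove the restriction $r\le r_0$:

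\begin{thm}[isolated solutions]\label{t:isolated}
Fix $\alpha>0$, an integer $K\ge1$, and radii $0<r<r'$ with $r<1$. If $M\ge N\alpha$ and $\A$ is stable, then
\[
\P\Big(Z(\A(G),r)\ge1\textup{ and }Z(\A(G),r')\le K\Big)=o_N(1)\,.
\]
\end{thm}

In the terminology of \cite{GHLS}, for $\iota\in(0,1)$, an algorithm \emph{locates an $\iota N$-isolated solution} if its output is within euclidean distance $(\iota N)^{1/2}/3$ of a solution that has no other solution within Hamming distance $\iota N$. On that event $Z(\A(G),\iota^{1/2}/3)=Z(\A(G),\iota^{1/2})=1$. Hence Theorem~\ref{t:isolated} replaces their bound $0.84233$ by $o_N(1)$, for every $\iota$.

Both theorems are proved by adding $k$ constraints to an arbitrary subset of a ball. The subset may be small, so the estimate of \cite{NS} no longer applies, and we prove two substitutes. The first concerns sets of small diameter: if some point satisfies, with room to spare, many constraints that the center clearly violates, then exponentially many points satisfy them. The second concerns sets of any diameter, and assumes large mean width in place of large cardinality.

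\subsection{Related work}\label{ss:lit}

``Add one constraint'' estimates for half-spaces are due to Talagrand \cite{Tal}. Nakajima and Sun \cite{NS} extended them to intervals and to subgaussian disorder. Our Section~\ref{s:entropy} is a variant of their Propositions~4.6 and 5.2. Our Proposition~\ref{p:wide} follows their strategy of extracting separated configurations, applying the central limit theorem in bounded dimension, and steering with a block of coordinates.

Isolation of typical solutions was predicted in \cite{KM,HK,APZ}. It was proved for the symmetric perceptron in \cite{PX,ALS} and in general in \cite{GL}. The comparison of $x^{1/2}$ with $x\log(1/x)$ comes from this line of work. The closest result to Theorem~\ref{t:ogp} is in \cite{GL}, where Poissonization and the FKG inequality show that only an exponentially small \emph{fraction} of solutions have another solution at a small linear distance. That estimate could be combined with Section~\ref{s:entropy} to give the gap for exact solutions. Our hardness proof needs the barrier for approximate solutions, which we obtain by a direct interpolation. Summing over solutions with weight $1/Z$, as in our Proposition~\ref{p:small}, also appears in \cite{GL}.

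The overlap gap method originates in \cite{GS} and was applied to polynomials in \cite{GJW}. The use of positive correlations along a resampling chain, to get vanishing success probability, is due to Huang and Sellke \cite{HS}. Moment computations give overlap gaps for the symmetric perceptron \cite{BDLZ,GKPX} and for very negative margins \cite{LSZ}. In the opposite limit $\kappa\to+\infty$, the algorithms of \cite{LSZ} attain the capacity up to a factor $1-o(1)$; by Theorem~\ref{t:hard}, a gap for stable algorithms nevertheless persists at each finite $\kappa$. Huang, Sellke, and Sun \cite{HSS} characterize what Lipschitz algorithms can achieve by a stochastic control problem. We are not aware of a rigorous comparison between that problem and the capacity at margin zero. Online algorithms form a different class, and their threshold was determined in \cite{JL}.

Algorithms that succeed at small density were given in \cite{KR,ALS2}, and those of \cite{ALS2} find solutions in connected clusters of linear diameter. The hardness of finding isolated solutions was posed as a problem in \cite{EG}. From \cite{GHLS} we take the idea of counting solutions in a ball around the output on a correlated instance. Their bound uses Pitt's inequality, and for unions of intervals it is limited to isolation radius at most $N^{1/2}/(\log N)^2$. A vanishing bound for online algorithms was proved in \cite{LS}.

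\subsection*{Organization}
\begin{itemize}
\item Section~\ref{s:entropy} recalls the estimate of \cite{NS} and deduces that the entropy is small near the capacity.
\item Section~\ref{s:ogp} contains the proofs of Theorems~\ref{t:ogp} and \ref{t:hard}.
\item Section~\ref{s:small} treats sets of small diameter and proves Theorem~\ref{t:dense}.
\item Section~\ref{s:wide} treats sets of any diameter and proves Theorem~\ref{t:isolated}.
\end{itemize}
All constants may depend on the model. We always take $N$ large, depending on the fixed parameters but not on $M$, $k$, the algorithm, or the sets and configurations involved. By the Berry--Esseen theorem, the law of $h_\sigma$ is within Kolmogorov distance $O(N^{-1/2})$ of the standard gaussian law, uniformly in $\sigma$. In particular we can fix $q>0$ with
\begin{equation}\label{e:q}
\P(h_\sigma\notin U)\ge q\quad\text{for all }\sigma\in\Sigma_N\,.
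\end{equation}
We write $\psi(x)\equiv-x\log x-(1-x)\log(1-x)$, and refer to \cite{BLM} for the standard concentration inequalities.

\section{Entropy near the capacity}\label{s:entropy}

This section shows that there are few approximate solutions just below the capacity.
\begin{itemize}
\item In \S\ref{ss:addone} we state the estimate of \cite{NS} and extend it to weighted sets.
\item In \S\ref{ss:soft} we use it to bound the partition function with soft constraints.
\end{itemize}

\subsection{Adding one constraint to a weighted set}\label{ss:addone}

Since $U$ contains an interval of positive length, we have the following.

\begin{thm}[{\cite[Thm.~1.5]{NS}}]\label{t:NS}
For each small $\zeta>0$ there is a constant $C_\zeta\ge1$ such that every $S\subseteq\Sigma_N$ with $|S|\ge e^{N\zeta}$ satisfies
\[
\P\Big(|\{\sigma\in S:h_\sigma\in U\}|<e^{-w}|S|\Big)\le\exp(-w/C_\zeta)\quad\text{for all }C_\zeta\le w\le N^{1/3}/C_\zeta\,.
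\]
\end{thm}

\begin{lem}\label{l:weighted}
Fix a small $\zeta>0$ and let $C\equiv C_{\zeta/2}$. Let $\mu$ be a probability measure on $\Sigma_N$ whose atoms are all at most $e^{-N\zeta}$, and let $X\equiv\mu(\{\sigma:h_\sigma\in U\})$. Then, uniformly over $\mu$ and $\beta\ge0$,
\[
\E\min\Big\{N,\log\Big(1+\frac{e^{-\beta}}X\Big)\Big\}\le16C\exp\Big(-\frac\beta{2C}\Big)+o_N(1)\,.
\]
\end{lem}

\begin{proof}
Let $n\equiv\lfloor e^{N\zeta}\rfloor\ge e^{N\zeta/2}$. The probability measures with atoms at most $1/n$ form a polytope whose vertices are the uniform measures on sets of size $n$. So $\mu$ is a mixture of these. If $X<e^{-w}/2$, then at least half of the mixture consists of sets for which the event in Theorem~\ref{t:NS} occurs. By Markov's inequality, $Y\equiv\log(1/(2X))$ satisfies
\[
\P(Y>w)\le2e^{-w/C}\quad\text{for }C\le w\le w_{\max}\equiv N^{1/3}/C\,.
\]
With $\theta\equiv1/(2C)$, it follows that
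\[
\E\big[X^{-\theta};Y\le w_{\max}\big]\le2^\theta\Big(e^{\theta C}+\int_C^{\infty}\theta e^{\theta w}\cdot2e^{-2\theta w}\,dw\Big)\le8\,.
\]
Since $\log(1+y)\le y^\theta/\theta$ for $y\ge0$, the expectation in the statement is at most $8e^{-\theta\beta}/\theta+2N\exp(-w_{\max}/C)$.
\end{proof}

\subsection{Soft constraints}\label{ss:soft}

For $0\le\beta\le\infty$, let $u_\beta$ equal $1$ on $U$ and $e^{-\beta}$ off $U$. Define
\[
Z_{M,\beta}\equiv\sum_{\sigma\in\Sigma_N}\prod_{a\le M}u_\beta\big(h_\sigma(\xi^a)\big)\,,
\]
so that $Z_{M,\infty}=Z_M$.

\begin{ppn}\label{p:entropy}
For each $\zeta>0$ there exist $\delta\in(0,\alpha_-/2]$ and $\beta\in[1,\infty)$ such that $\E\log Z_{M,\beta}\le2N\zeta$ for $M=\lceil N(\alpha_N-\delta)\rceil$ and $N$ large.
\end{ppn}

\begin{proof}
We may assume $\zeta$ is small. Write $\log_{N\zeta}z\equiv\max\{\log z,N\zeta\}$. Consider any weights $f:\Sigma_N\to[0,1]$ that are independent of $\xi$. Put $F_\circ\equiv\sum_\sigma f(\sigma)$ and $F_b\equiv\sum_\sigma f(\sigma)u_b(h_\sigma)$. If $F_\circ<e^{N\zeta}$, then $\log_{N\zeta}F_b=N\zeta$ for all $b$. Otherwise Lemma~\ref{l:weighted} applies to $\mu=f/F_\circ$, and we have $F_\infty=F_\circ X$ and $F_b\le F_\circ(X+e^{-b})$. The truncated logarithms lie in $[0,N]$, so for finite $b\ge0$,
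\begin{equation}\label{e:harden}
\E\big[\log_{N\zeta}F_b-\log_{N\zeta}F_\infty\big]\le16C\exp\Big(-\frac b{2C}\Big)+o_N(1)\,.
\end{equation}
Let $M'\equiv\lceil N(\alpha_N+\delta)\rceil$. We pass from $Z_{M,\beta}$ to $Z_{M'}$ one row at a time, each time taking $f$ to be the product of the other factors. For the first $M$ rows we replace $u_\beta$ by $u_\infty$. For the other $M'-M$ rows we replace $u_0\equiv1$ by $u_\infty$. Summing \eqref{e:harden} gives
\[
\E\log Z_{M,\beta}\le\E\log_{N\zeta}Z_{M'}+16CN\big(\alpha_+e^{-\beta/(2C)}+2\delta\big)+o(N)\,.
\]
By \eqref{e:threshold}, the first term on the right is $N\zeta+o(N)$. As $C$ depends on neither $\beta$ nor $\delta$, the second term is at most $N\zeta/2$ for $\beta$ large and $\delta$ small.
\end{proof}

\section{Overlap gap and hardness below the capacity}\label{s:ogp}

We now turn to the hard phase.
\begin{itemize}
\item In \S\ref{ss:pairs} we bound a partition function of nearby pairs and prove Theorem~\ref{t:ogp}.
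\item In \S\ref{ss:resample} we collect basic facts on resampling rows.
\item In \S\ref{ss:chain} we prove Theorem~\ref{t:hard}.
\end{itemize}

\subsection{Pairs at small distance}\label{ss:pairs}

The following estimate is standard (cf.\ \cite{GL}).

\begin{lem}\label{l:split}
There are $c_1,\epsilon_1>0$ such that, for each fixed $\epsilon\in(0,\epsilon_1)$ and $N$ large, we have $\P(h_\sigma\in U,h_\tau\notin U)\ge c_1x^{1/2}$ whenever $\dist(\sigma,\tau)=Nx$ with $\epsilon\le x\le\epsilon_1$.
\end{lem}

\begin{proof}
By Assumption~\ref{a:model} there are $t\in\R$ and $\ell\in(0,1]$ such that one of the intervals $(t-\ell,t)$ and $(t,t+\ell)$ lies in $U$, and the other in its complement. Suppose $(t,t+\ell)\subseteq U$; in the other case, reverse the sign of $Y$ in the event below. Let $\epsilon_1\equiv\ell^2/9$. The variables $X\equiv(h_\sigma+h_\tau)/2$ and $Y\equiv(h_\sigma-h_\tau)/2$ involve disjoint sets of coordinates, so they are independent. Their variances are $1-x$ and $x$. On the event
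\[
\big\{|X-t|<x^{1/2}\,,\ x^{1/2}<Y<2x^{1/2}\big\}
\]
we have $h_\sigma\in(t,t+\ell)$ and $h_\tau\in(t-\ell,t)$. By the Berry--Esseen theorem, this event has probability at least $2c_1x^{1/2}-o_N(1)$, where $c_1>0$ depends only on $t$.
\end{proof}

\begin{ppn}\label{p:pairs}
In the setting of Lemma~\ref{l:split}, let $d=Nx$ be an integer with $\epsilon\le x\le\epsilon_1$, and for finite $\beta\ge0$ let
\[
W(d)\equiv\sum_{\sigma,\tau:\dist(\sigma,\tau)=d}\exp\big(-\beta H(\sigma)-H(\tau)\big)\,.
\]
Then $\E\log W(d)\le\E\log Z_{M,\beta}+N\psi(x)-Mc_1x^{1/2}/2$.
\end{ppn}

\begin{proof}
Introduce the penalty on $\tau$ one constraint at a time, setting
\[
W_j\equiv\sum_{\sigma,\tau:\dist(\sigma,\tau)=d}e^{-\beta H(\sigma)}\prod_{a\le j}u_1\big(h_\tau(\xi^a)\big)\,.
\]
Then $W_0=\binom Nd Z_{M,\beta}\le e^{N\psi(x)}Z_{M,\beta}$ and $W_M=W(d)$. Let $\langle\cdot\rangle$ be the average over pairs with the weights of $W_j$, after deleting both factors that involve $\xi^j$. These weights are independent of $\xi^j$. Evaluating $h_\sigma$ and $h_\tau$ at $\xi^j$, we have
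\[
\frac{W_j}{W_{j-1}}=1-(1-e^{-1})\frac{\langle u_\beta(h_\sigma)\Ind{h_\tau\notin U}\rangle}{\langle u_\beta(h_\sigma)\rangle}
\le1-\frac12\big\langle\Ind{h_\sigma\in U,h_\tau\notin U}\big\rangle\,,
\]
because the denominator is at most one. Lemma~\ref{l:split} then gives $\E\log(W_j/W_{j-1})\le-c_1x^{1/2}/2$, and we sum over $j$.
\end{proof}

The gain per constraint in Proposition~\ref{p:pairs} depends on neither $\beta$ nor the size of $Z_{M,\beta}$. This lets us choose $\zeta$ afterwards.

\begin{proof}[Proof of Theorem~\ref{t:ogp}]
Let $c_\star\equiv c_1\alpha_-/20$, and choose $\epsilon_\star\in(0,\epsilon_1]$ so that $\psi(x)\le c_\star x^{1/2}$ on $[0,\epsilon_\star]$. Given $\epsilon$, take $\delta$ and $\beta$ from Proposition~\ref{p:entropy} with $2\zeta=c_\star\epsilon^{1/2}$. Adding rows can only increase $H$, which preserves the conclusion of the theorem. So we may assume $M=\lceil N(\alpha_N-\delta)\rceil\ge N\alpha_-/2$. For $d=Nx$ with $\epsilon\le x\le\epsilon_\star$, Proposition~\ref{p:pairs} gives
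\[
\E\log W(d)\le(1+1-5)Nc_\star x^{1/2}=-3Nc_\star x^{1/2}\,.
\]
Changing one row changes $\log W(d)$ by at most $\beta+1$, and $M=O(N)$. By the bounded differences inequality and a union bound, with probability at least $1-e^{-cN}$ we have $\log W(d)\le-2Nc_\star x^{1/2}$ for all such $d$. On this event, every pair at distance $d$ has $\beta H(\sigma)+H(\tau)\ge2Nc_\star x^{1/2}$. The theorem follows with $\gamma\equiv c_\star\epsilon^{1/2}/\beta$.
\end{proof}

\subsection{Resampling rows}\label{ss:resample}

For fixed $\omega$, let $\A=\sum_{I\subseteq[M]}\A_I$ be the Hoeffding decomposition with respect to the rows. Thus $\A_I$ depends only on the rows in $I$, and has mean zero in each of them. Let $J\subseteq[M]$ be a random set independent of $(G,\omega)$, and obtain $G^J$ from $G$ by resampling the rows in $J$. By orthogonality,
\begin{equation}\label{e:hoeffding}
\E\|\A(G)-\A(G^J)\|^2=2\sum_I\P(I\cap J\ne\varnothing)\,\E\|\A_I\|^2\,,\qquad N\Delta=2\sum_I\frac{|I|}M\E\|\A_I\|^2\,.
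\end{equation}

\begin{lem}\label{l:resample}
If $\P(a\in J)\le k/M$ for all $a\le M$, then $\P(\|\A(G)-\A(G^J)\|>rN^{1/2})\le k\Delta/r^2$.
\end{lem}

\begin{proof}
Use $\P(I\cap J\ne\varnothing)\le k|I|/M$ in \eqref{e:hoeffding}, and apply Markov's inequality.
\end{proof}

We can now check the examples after Definition~\ref{d:stable}. In (a), the decomposition of $P$ has only terms with $|I|\le D$, and clipping is a contraction. In (b), the gaussian Poincar\'e inequality bounds $N\Delta$ by $2/M$ times the expected squared Frobenius norm of the Jacobian, which is at most $NL^2$. In (c), every Hermite polynomial occurring in $\A_I$ has degree at least $|I|$, and
\[
1-(1-\eta)^{|I|/2}\ge1-e^{-|I|/M}\ge\frac{|I|}{2M}\,.
\]
Hence $N\Delta\le2\E\|\A(G)-\A(\tilde G)\|^2$, which is $o(N)$ because the outputs lie in $[-1,1]^N$.

\subsection{Failure of stable algorithms}\label{ss:chain}

We resample a number of rows that is too small to remove the barrier, but large enough to destroy all the approximate solutions inside it.

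\begin{proof}[Proof of Theorem~\ref{t:hard}]
Recall $q$ from \eqref{e:q}. Since $\psi(\epsilon)=o(\epsilon^{1/2})$, we can fix $\epsilon\in(0,\epsilon_\star/2]$ such that
\[
\theta\equiv c_\star\epsilon^{1/2}/4\le\alpha_-/2\quad\text{and}\quad\psi(\epsilon)\le q\theta/64\,.
\]
Take $\delta$ and $\gamma$ from Theorem~\ref{t:ogp}, decreased if necessary so that $\delta\le\alpha_-/2$ and $\gamma\le q\theta/8$. Then $N\theta\le M$. Let $r\equiv\epsilon^{1/2}/2$.

Let $(G_s)_{s\ge0}$ be the stationary process in which each row is resampled at the rings of its own Poisson clock of rate $1/M$. Given $0<k\le N\theta$, let $T$ be the power of two with $N\theta/2<Tk\le N\theta$. We run $\A$ on $G_0,G_k,\ldots,G_{Tk}$ with a common seed, and say that it succeeds when the event defining $p$ occurs. If it succeeds on $G_{jk}$, let $\sigma^j$ be the first witness in a fixed ordering of $\Sigma_N$; otherwise let $\sigma^j$ be a fixed point of $\Sigma_N$. Let $E_j$ be the event that $\A$ succeeds on both $G_{(j-1)k}$ and $G_{jk}$, and that the two outputs are within distance $rN^{1/2}$. Write $P_j\equiv\P(E_1\cap\cdots\cap E_j)$.\smallskip

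\noindent\textit{Step 1. Lower bound on $P_T$.} Given the seed, the clocks, and the rows not resampled by time $k$, the matrices $G_0$ and $G_k$ are i.i.d. So $\A$ succeeds on both with probability at least $p^2$, and Lemma~\ref{l:resample} gives $P_1\ge p^2-k\Delta/r^2$. The process is Markov and reversible, and each $E_j$ is symmetric in its two instances. Hence, given $(G_{jk},\omega)$, the events $E_1\cap\cdots\cap E_j$ and $E_{j+1}\cap\cdots\cap E_{2j}$ are independent and equally likely. Jensen's inequality gives $P_{2j}\ge(P_j)^2$, and so $P_T\ge(P_1)^T$.\smallskip

\noindent\textit{Step 2. Upper bound on $P_T$.} Let $n$ be the number of rows resampled by time $Tk$. Consider the events
\begin{enumerate}[(I)]
\item the conclusion of Theorem~\ref{t:ogp} holds for $G_0$;
\item $N\theta/4\le n\le2N\theta$;
\item every $\tau$ with $\dist(\sigma^0,\tau)\le N\epsilon$ has $H_{G_{Tk}}(\tau)>N\gamma$.
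\end{enumerate}
The variable $n$ is binomial with mean $M(1-e^{-Tk/M})\in[3N\theta/8,N\theta]$, so (I) and (II) fail with exponentially small probability. Now condition on $G_0$, the seed, and clocks satisfying (II). The $n$ resampled rows of $G_{Tk}$ are then i.i.d.\ copies of $\xi$, and $N\gamma\le qn/2$. By \eqref{e:q}, the Chernoff bound, and a union bound over $\tau$, the event (III) fails with conditional probability at most
\[
\exp\big(N\psi(\epsilon)-qn/8\big)\le\exp(-Nq\theta/64)\,.
\]

Suppose that (I), (II), and $E_1,\ldots,E_T$ all hold. For each $j\le T$,
\[
H_{G_0}(\sigma^j)\le N\gamma+n\le3N\theta<Nc_\star\epsilon^{1/2}\,,
\]
so (I) implies $\dist(\sigma^0,\sigma^j)\notin[N\epsilon,2N\epsilon]$. Moreover
\[
\dist(\sigma^{j-1},\sigma^j)=\|\sigma^{j-1}-\sigma^j\|^2/4\le9Nr^2/4<N\epsilon\,.
\]
By induction $\dist(\sigma^0,\sigma^j)<N\epsilon$ for all $j\le T$. Taking $\tau=\sigma^T$ shows that (III) fails. Therefore $P_T\le e^{-c'N}$, where $c'>0$ depends only on the model.\smallskip

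Together, the two steps give $p^2-k\Delta/r^2\le e^{-c'N/T}\le e^{-c'k/\theta}$. This is the claimed bound with $c\equiv\min\{\theta,c'/\theta\}$. For a stable algorithm, take $k=\min\{cN,\Delta^{-1/2}\}$.
\end{proof}

\section{Adding constraints to a set of small diameter}\label{s:small}

For $S\subseteq\Sigma_N$, let $S[\xi^1,\ldots,\xi^n]$ denote the set of $\sigma\in S$ with $h_\sigma(\xi^a)\in U$ for all $a\le n$.
\begin{itemize}
\item In \S\ref{ss:transport} we estimate the size of this set when $S$ lies in a small ball.
\item In \S\ref{ss:dense.proof} we deduce Theorem~\ref{t:dense}.
\end{itemize}
Fix an open interval $V$ at distance $\ell>0$ from $U$, and let $U_s\equiv\{t:[t-s,t+s]\subseteq U\}$. Given $x\in\Sigma_N$, call a vector $\xi$ \textbf{adverse} to $x$ if
\[
h_x(\xi)\in V\quad\text{and}\quad\sum_{i\le N}(\xi_i)^4\le2N\,\E[(\xi_1)^4]\,.
\]

\subsection{A change of measure}\label{ss:transport}

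A point near $x$ can satisfy an adverse constraint only through a large deviation. Moving the constraint slightly back towards typical behavior then gains a large factor in probability.

\begin{lem}\label{l:transport}
For all $s,\Lambda>0$ there exists $\rho>0$ such that the following holds for $N$ large. Let $\dist(\sigma,x)\le N\rho$, and let $B_\sigma$ be the set of vectors $\xi$ that are adverse to $x$ and have $h_\sigma(\xi)\in U$. There is a Markov kernel $Q_\sigma(\xi,d\xi')$ from $B_\sigma$ to $\R^N$ such that
\begin{enumerate}[\upshape(i)]
\item almost surely, $|h_\tau(\xi)-h_\tau(\xi')|\le s$ for all $\tau\in\Sigma_N$;
\item $\int_{B_\sigma}\P(d\xi)\,Q_\sigma(\xi,\cdot)\le e^{-\Lambda}\,\P(\xi\in\cdot)$.
\end{enumerate}
\end{lem}

\begin{proof}
We start with one coordinate. Let $\pi$ be the law of $\xi_1$, and for $\theta\ne0$ let $L_\theta(y)\equiv e^{\theta y}/\E e^{\theta\xi_1}$. Keep the value $y$ with probability $\min\{1,1/L_\theta(y)\}$, and otherwise redraw it from the law proportional to $(1-L_\theta)_+\,\pi$. This kernel carries $L_\theta\pi$ to $\pi$. Since $\E e^{\theta\xi_1}\ge1$, the chance of redrawing is at most $|\theta y|$.

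As $\theta\to0^\pm$, the function $(1-L_\theta(y))_+/|\theta|$ converges to $(\mp y)_+$, and it is bounded by $|y|+\nu|\theta|/2$. Also $\E(\pm\xi_1)_+>0$. By dominated convergence, the redrawn value has mean absolute value at most a constant $C_0$ for all small $|\theta|$.

Now let $\lambda\equiv(\Lambda+3)/\ell$. Every $\xi\in B_\sigma$ satisfies $(\xi,v)\ge\ell$ for exactly one of the two vectors $v=\pm(\sigma-x)/N^{1/2}$. Let $Q^v$ apply the above kernel, with $\theta=\lambda v_i$, independently to each coordinate in the support of $v$. That support has size at most $N\rho$. For $\xi\in B_\sigma$, the fourth moment condition and the Cauchy--Schwarz inequality give
\[
\int\|\xi-\xi'\|_1\,Q^v(\xi,d\xi')\le\frac{2\lambda}{N^{1/2}}\sum_{i:v_i\ne0}|\xi_i|(|\xi_i|+C_0)\le C_1\lambda(N\rho)^{1/2}\,,
\]
where $C_1$ depends only on the model. Choose $\rho$ so that $C_1\lambda\rho^{1/2}\le s/2$ and $2\nu\lambda^2\rho\le1$. Let $Q_\sigma(\xi,\cdot)$ be $Q^v(\xi,\cdot)$ conditioned on $\|\xi-\xi'\|_1\le sN^{1/2}$. Then (i) holds, and $Q_\sigma(\xi,\cdot)\le2Q^v(\xi,\cdot)$ by Markov's inequality.

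The kernel $Q^v$ carries the tilted law $L^v\P$ to $\P$, where $L^v\equiv e^{\lambda(\xi,v)}/\E e^{\lambda(\xi,v)}$. Since $\|v\|^2\le4\rho$, on the event $(\xi,v)\ge\ell$ we have $L^v\ge\exp(\lambda\ell-2\nu\lambda^2\rho)\ge e^{\Lambda+2}$. Each of the two choices of $v$ therefore contributes at most $2e^{-\Lambda-2}\,\P(\xi\in\cdot)$ to the left side of (ii).
\end{proof}

\begin{ppn}\label{p:small}
Let $s,\Lambda,\rho$ be as in Lemma~\ref{l:transport}, and let $S$ be any set of points within Hamming distance $N\rho$ of $x$. Let $E$ be the event that $\xi^1,\ldots,\xi^n$ are all adverse to $x$, and that some $\sigma\in S$ has $h_\sigma(\xi^a)\in U_{2s}$ for all $a\le n$. Then for all $n,K\ge1$,
\[
\P\Big(E\cap\big\{|S[\xi^1,\ldots,\xi^n]|\le K\big\}\Big)\le Ke^{-\Lambda n}\,.
\]
\end{ppn}

\begin{proof}
Write $\Xi\equiv(\xi^1,\ldots,\xi^n)$, and define $S_t[\Xi]$ in the same way as $S[\Xi]$, with $U_t$ in place of $U$. With the convention $0/0=0$, the probability in question is at most
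\[
K\sum_{\sigma\in S}\E\bigg[\frac{\Ind{\sigma\in S_{2s}[\Xi]}}{|S[\Xi]|}\,;\ \Xi\in(B_\sigma)^n\bigg]\,.
\]
In the term indexed by $\sigma$, apply $Q_\sigma$ independently to each row to obtain $\Xi'$. Property (i) gives $S_{2s}[\Xi]\subseteq S_s[\Xi']\subseteq S[\Xi]$. So the ratio is at most $\Ind{\sigma\in S_s[\Xi']}/|S_s[\Xi']|$. By property (ii), the whole expression is then at most
\[
Ke^{-\Lambda n}\sum_{\sigma\in S}\E\bigg[\frac{\Ind{\sigma\in S_s[\Xi]}}{|S_s[\Xi]|}\bigg]\le Ke^{-\Lambda n}\,.\qedhere
\]
\end{proof}

\subsection{Many solutions near the output}\label{ss:dense.proof}

\begin{proof}[Proof of Theorem~\ref{t:dense}]
By the central limit theorem and the law of large numbers, there is $q_1>0$ such that $\xi$ is adverse to any given $x$ with probability at least $8q_1$. Call row $a$ \emph{tight} for $\sigma$ if $h_\sigma(\xi^a)\in U\setminus U_{2s}$. Since $U$ has finitely many boundary points, this has probability at most $Cs$ for $N$ large. Fix $s>0$, depending on $\alpha$, so small that
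\begin{equation}\label{e:tight}
\P\big(\text{some $\sigma\in\Sigma_N$ has more than $q_1M$ tight rows}\big)\le2^{N+M}(Cs)^{q_1M}\le e^{-M}\,.
\end{equation}
Take $\rho$ from Lemma~\ref{l:transport} with $\Lambda\equiv3/(2q_1)$, and let $r_0\equiv\rho^{1/2}/2$.

Let $J$ be a uniformly random subset of $[M]$ of size $k$. Let $S$ be the set of $\sigma\in\Sigma_N$ that satisfy all constraints outside $J$ and have $\|\sigma-\A(G^J)\|\le2rN^{1/2}$. Let $x$ be the first point of $S$, or a fixed point if $S$ is empty. Then $S$ lies within Hamming distance $4Nr^2\le N\rho$ of $x$. Both $S$ and $x$ are determined by $(J,G^J,\omega)$, and given this triple, the rows $(\xi^a)_{a\in J}$ of $G$ are i.i.d.\ copies of $\xi$.

Let $\sigma^*$ be the first solution within distance $rN^{1/2}$ of $\A(G)$, or a fixed point if there is none. The pair $(G,\sigma^*)$ is independent of $J$. We discard three events:
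\begin{enumerate}[(I)]
\item $\|\A(G)-\A(G^J)\|>rN^{1/2}$. By Lemma~\ref{l:resample}, this has probability at most $k\Delta/r^2$.
\item More than $2q_1k$ rows in $J$ are tight for $\sigma^*$. By \eqref{e:tight} and Hoeffding's inequality for sampling without replacement, this has probability at most $e^{-M}+\exp(-2q_1^2k)$.
\item Fewer than $4q_1k$ rows in $J$ are adverse to $x$. By the Chernoff bound, this has probability at most $e^{-q_1k}$.
\end{enumerate}
Suppose the event in the theorem occurs but none of (I)--(III) does. The triangle inequality gives $\sigma^*\in S$ and $|S[(\xi^a)_{a\in J}]|\le Z(\A(G),3r)\le e^k$. Also, there is a set $J'\subseteq J$ of at least $2q_1k$ adverse rows with $h_{\sigma^*}(\xi^a)\in U_{2s}$ for all $a\in J'$.

For each of the at most $2^k$ choices of $J'$, condition further on the rows in $J\setminus J'$, and apply Proposition~\ref{p:small} to the set $S[(\xi^a)_{a\in J\setminus J'}]$. The total probability is at most $2^ke^k\exp(-2\Lambda q_1k)\le e^{-k}$. Adding the four bounds proves the theorem with $c\equiv2q_1^2$.
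\end{proof}

\section{Adding constraints to a set of any diameter}\label{s:wide}

It remains to prove Theorem~\ref{t:isolated}.
\begin{itemize}
\item In \S\ref{ss:wide} we prove an ``add one constraint'' estimate for sets of large width.
\item In \S\ref{ss:anticonc} we show that the number of survivors is unlikely to be both positive and bounded, and deduce the theorem.
\end{itemize}

\subsection{Sets of large width}\label{ss:wide}

Define the one-sided \textbf{width} of a nonempty set $S\subseteq\Sigma_N$ by
\[
\wid(S)\equiv\E\max_{\sigma\in S}(-h_\sigma)_+\,.
\]

\begin{ppn}\label{p:wide}
For all $b_1<b_2$ and $\epsilon>0$ there exists $\wid_\star<\infty$ such that, for $N$ large, every $S$ with $\wid(S)\ge\wid_\star$ contains a point $\tau$ with
\begin{equation}\label{e:wide}
\P\Big(h_\tau\ge b_2\textup{ and }h_\sigma\notin(b_1,b_2)\textup{ for all }\sigma\in S\Big)\le\epsilon\,.
\end{equation}
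\end{ppn}

\begin{proof}
Let $R\equiv4/\epsilon^{1/2}$, $R'\equiv R+|b_1|$, and $\chi\equiv(b_2-b_1)/4$. For $\tau\in S$, let $S_\tau$ be the set of points of $S$ within Hamming distance $N\rho$ of $\tau$, where $\rho>0$ is chosen in Step~1.\smallskip

\noindent\textit{Step 1. Steering in a small ball.} Suppose that $\E\max_{\sigma\in S_\tau}(h_\tau-h_\sigma)\ge R'$ for some $\tau\in S$. Let
\[
Y_j\equiv\max_{\sigma\in S_\tau}\frac1{N^{1/2}}\sum_{i\le j}\xi_i(\tau_i-\sigma_i)\,.
\]
The sequence $\E Y_j$ starts at zero, ends at or above $R'$, and moves by at most $2/N^{1/2}$ per step. Given $t\in[0,R']$, choose $j$ with $|\E Y_j-t|\le2/N^{1/2}$, and let $\sigma^t$ be the first maximizer in $Y_j$. Replacing $\xi_i$ by an independent copy $\xi_i'$ decreases $Y_j$ by at most $|\xi_i-\xi_i'|\,|\tau_i-\sigma^t_i|/N^{1/2}$. The one-sided Efron--Stein inequality and the Cauchy--Schwarz inequality give
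\[
\Var Y_j\le\frac4N\,\E\sum_{i:\sigma^t_i\ne\tau_i}\big((\xi_i)^2+1\big)\le C\rho^{1/2}\,.
\]
The entries $(\xi_i)_{i>j}$ are independent of $(Y_j,\sigma^t)$. Their contribution to $h_\tau-h_{\sigma^t}$ has conditional mean zero and conditional variance at most $4\rho$. Thus
\[
\E\big[(h_\tau-h_{\sigma^t}-t)^2\big]\le C\rho^{1/2}+4\rho+4/N\,.
\]
By Chebyshev's inequality we can fix $\rho$ so that, with probability at least $1-\epsilon/2$, we have $|h_\tau-h_{\sigma^t}-t|<\chi$ for all $t$ in the finite set $\chi\mathbb Z\cap[0,R']$. If also $b_2\le h_\tau\le R$, then one of these $t$ is within $\chi$ of $h_\tau-(b_1+b_2)/2$, and so $h_{\sigma^t}\in(b_1,b_2)$. Since $\P(h_\tau>R)\le\epsilon/2$, we obtain \eqref{e:wide}.\smallskip

\noindent\textit{Step 2. Separated points.} Suppose that $S$ contains $n>(1+2/\rho^{1/2})^m$ points at pairwise Hamming distance more than $N\rho$, where $m$ is a constant chosen below. After rescaling, they are unit vectors at pairwise distance more than $2\rho^{1/2}$. They cannot all lie within $\rho^{1/2}/2$ of a subspace of dimension less than $m$. Indeed, their projections would be $\rho^{1/2}$-separated points of its unit ball, contradicting the volume bound. So we can greedily select $m$ of them, each at distance at least $\rho^{1/2}/2$ from the span of the previous ones.

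Let $(z_j)_{j\le m}$ be a centered gaussian vector whose covariance is the Gram matrix of any such sequence. Given the earlier coordinates, $z_j$ has variance in $[\rho/4,1]$ and a mean $\mu_j$ with $\E[(\mu_j)^2]\le1$. If $|\mu_j|\le R$, then $z_j\in(b_1,b_2)$ with conditional probability at least some $c>0$ that does not depend on $m$. By Markov's inequality, $|\mu_j|\le R$ for at least half of the indices, except with probability $2/R^2$. Hence
\[
\P\big(z_j\notin(b_1,b_2)\text{ for all }j\le m\big)\le2/R^2+(1-c)^{m/2}\le\epsilon/2\,,
\]
where the last inequality determines our choice of $m$.

For $N$ large, the same probability for the values $h_\sigma$ at the $m$ selected points is at most $\epsilon$. If not, pass to a subsequence of counterexamples along which the Gram matrices converge. The condition on distances to spans is closed, and so is the event. The central limit theorem in $\R^m$ and the portmanteau theorem then contradict the last display. So in this case \eqref{e:wide} holds for any $\tau$.\smallskip

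\noindent\textit{Step 3. Conclusion.} Fix $n$ as in Step~2 and let $\wid_\star\equiv n(R'+1)$. If Step~2 does not apply, then a maximal separated subset $T\subseteq S$ has fewer than $n$ points, and the sets $(S_\tau)_{\tau\in T}$ cover $S$. Consequently
\[
\wid_\star\le\wid(S)\le\sum_{\tau\in T}\Big(1+\E\max_{\sigma\in S_\tau}(h_\tau-h_\sigma)\Big)\,,
\]
so Step~1 applies to some $\tau\in T$.
\end{proof}

\subsection{Anticoncentration of the number of survivors}\label{ss:anticonc}

The number of points surviving $k$ constraints is a symmetric function of those constraints. For large $k$, its law therefore hardly changes when we bias one of them. We exploit this by making one constraint either very weak or very strong.

\begin{ppn}\label{p:anticonc}
Fix $c_0>0$ and an integer $K\ge1$. Let $x\in[-1,1]^N$, and let $S$ be any set of points $\sigma\in\Sigma_N$ with $(\sigma,x)\ge Nc_0$. Then $n_k\equiv|S[\xi^1,\ldots,\xi^k]|$ satisfies
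\[
\P(1\le n_k\le K)\to0\quad\text{as }\min\{k,N\}\to\infty\,,
\]
uniformly over $x$ and $S$.
\end{ppn}

\begin{proof}
Let $\phi(y)\equiv(\sgn y-\E\sgn\xi_1)/2$, so that $|\phi|\le1$ and $\E\phi(\xi_1)=0$. For $|\lambda|\le N^{1/2}$, let $\P_\lambda$ be the law under which the last row $\xi=\xi^k$ is reweighted by the density
\[
L_\lambda(\xi)\equiv\prod_{i\le N}\Big(1+\frac{\lambda x_i\phi(\xi_i)}{N^{1/2}}\Big)\,,\qquad\text{for which }\E[(L_\lambda)^2]\le e^{\lambda^2}\,.
\]
Let $F$ be an event that is symmetric in the $k$ rows. The functions $\P(F\,|\,\xi^a)-\P(F)$ are the projections of $\mathbf 1_F$ onto $k$ orthogonal subspaces, and they have equal $L^2$ norms. Each norm is thus at most $k^{-1/2}$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:tilt}
|\P_\lambda(F)-\P(F)|\le e^{\lambda^2/2}k^{-1/2}\,.
\end{equation}
Let $c_2\equiv c_0\E|\xi_1|/2$. For $\lambda>0$ and $\sigma\in S$, under $\P_\lambda$ the variable $h_\sigma$ has mean at least $c_2\lambda$ and variance at most $2$. By Assumption~\ref{a:model} there is $B>0$ such that $(B,\infty)$ is either contained in $U$ or disjoint from it. Fix $\epsilon>0$. By Chebyshev's inequality, there is $\lambda_0\ge2B/c_2$ such that
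\begin{equation}\label{e:shift}
\P_\lambda(h_\sigma\le B)\le\frac\epsilon{K+1}\quad\text{for all }\sigma\in S\text{ and }\lambda_0\le\lambda\le N^{1/2}\,.
\end{equation}

\noindent\textit{Case 1. $(B,\infty)\subseteq U$.} Let $1\le j\le K$. Applying \eqref{e:shift} to $j$ survivors of the first $k-1$ rows, and \eqref{e:q} to one of them, we find
\[
\P_{\lambda_0}(n_k\ge j)\ge\P(n_{k-1}\ge j)-\epsilon\,,\qquad
\P(n_k\ge j)\le\P(n_{k-1}\ge j)-q\,\P(n_{k-1}=j)\,.
\]
By \eqref{e:tilt}, $q\,\P(n_{k-1}=j)\le\epsilon+\exp(\lambda_0^2/2)k^{-1/2}$. Since $\epsilon$ is arbitrary, summing over $j$ proves the claim.\smallskip

\noindent\textit{Case 2. $U\subseteq(-\infty,B]$.} For $T\subseteq S$ let $f_\lambda(T)\equiv\P_\lambda(1\le|T[\xi]|\le K)$, which vanishes if $T$ is empty. Fix $\lambda\ge\lambda_0$. We show that $f_\lambda(T)$ is small both for narrow and for wide sets $T$.

Let $\xi^+$ and $\xi^-$ be independent, with densities $L_\lambda$ and $L_{-\lambda}$. Taking each coordinate from one of the two by an independent fair coin produces an unbiased vector $\xi$, and $\E(\xi\,|\,\xi^+)=(\xi^+-\E\xi^+)/2$. By Jensen's inequality,
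\[
\E_\lambda\max_{\sigma\in T}(\E_\lambda h_\sigma-h_\sigma)_+\le2\wid(T)\,.
\]
If $T[\xi]$ is nonempty, this maximum is at least $c_2\lambda-B\ge c_2\lambda/2$. So Markov's inequality gives $f_\lambda(T)\le\epsilon$ whenever $\wid(T)\le\epsilon c_2\lambda/4$.

Next choose $K+1$ disjoint bounded open intervals inside $U$. Apply Proposition~\ref{p:wide} to each of them with error $e^{-\lambda^2}\epsilon^2/(K+1)^2$, and let $\wid_\star(\lambda)$ be the largest of the resulting constants. Suppose $\wid(T)\ge\wid_\star(\lambda)$. By the Cauchy--Schwarz inequality, each of the events in \eqref{e:wide} has $\P_\lambda$-probability at most $\epsilon/(K+1)$. Combining this with \eqref{e:shift}, every one of the $K+1$ intervals contains some $h_\sigma$ with $\sigma\in T$, except with $\P_\lambda$-probability $2\epsilon$. So $f_\lambda(T)\le2\epsilon$.

Finally let $m\equiv\lceil1/\epsilon\rceil$. Choose constants $\lambda_0\le\lambda_1<\cdots<\lambda_m$ recursively so that the intervals $[\epsilon c_2\lambda_i/4,\wid_\star(\lambda_i)]$ are disjoint. For any $T$, at most one of them contains $\wid(T)$, so $m^{-1}\sum_{i=1}^mf_{\lambda_i}(T)\le3\epsilon$. Take $T=S[\xi^1,\ldots,\xi^{k-1}]$ and apply \eqref{e:tilt} to obtain
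\[
\P(1\le n_k\le K)\le3\epsilon+\exp(\lambda_m^2/2)\,k^{-1/2}
\]
for $N$ large. Again $\epsilon$ is arbitrary, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:isolated}]
Choose $t>0$ with $r+t<1$ and $r+2t\le r'$. Choose integers $k=k(N)\le M$ with $k\to\infty$ and $k\Delta\to0$. Let $J$ be a uniformly random subset of $[M]$ of size $k$, and let $x\equiv\A(G^J)$. Let $S$ be the set of $\sigma\in\Sigma_N$ that satisfy all constraints outside $J$ and have $\|\sigma-x\|\le(r+t)N^{1/2}$. Every $\sigma\in S$ satisfies
\[
(\sigma,x)\ge\frac{N-\|\sigma-x\|^2}2\ge N\,\frac{1-(r+t)^2}2\,.
\]
By Lemma~\ref{l:resample}, $\|\A(G)-x\|\le tN^{1/2}$ with probability $1-o_N(1)$. When this holds, the event in the theorem implies $1\le|S[(\xi^a)_{a\in J}]|\le K$. Given $(J,G^J,\omega)$, the set $S$ is fixed and the rows $(\xi^a)_{a\in J}$ are i.i.d.\ copies of $\xi$. By Proposition~\ref{p:anticonc}, the last event has probability $o_N(1)$.
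\end{proof}

\end{document}
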